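\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\spt}{spt}

\title[Betti numbers controlled by the index]{The Betti numbers controlled by the index of a free boundary minimal hypersurface of a convex body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine, for every $n\geq 9$, which Betti numbers of a free boundary minimal hypersurface of a convex body in $\R^{n+1}$ can be bounded in terms of its Morse index. The known bounds for $b_1$ and $b_{n-1}$ are the only ones. For each $2\leq k\leq n-2$ we find strictly convex bodies converging smoothly to the unit ball and containing smooth embedded free boundary minimal hypersurfaces with bounded index, bounded volume and $b_k\to\infty$. The same holds in $\R^9$ for $3\leq k\leq 5$. The ambient metric is Euclidean throughout.
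\end{abstract}
\maketitle

\section{Introduction}
This paper asks how much of the topology of a free boundary minimal hypersurface of a convex body is controlled by its index. Following work of Ros \cite{Ros} and Savo \cite{Savo}, harmonic one-forms were used by Sargent \cite{Sar} and by Ambrozio, Carlotto and Sharp \cite{ACS} to bound two of the Betti numbers by the index, with a constant depending only on the dimension. For hypersurfaces of dimension two or three this accounts for all the Betti numbers, and it is natural to hope for similar estimates in every degree. We show that in high dimensions there is no such estimate, linear or not, in any other degree.

\subsection{Convex Bodies and the Index}
By a \emph{convex body} we mean a smooth compact domain $B\subset\R^{n+1}$ whose boundary has positive definite second fundamental form $\mathrm{II}$. The closed unit ball is denoted by $\B$. A compact, properly immersed hypersurface $M^n\subset B$ is a \emph{free boundary minimal hypersurface} if its mean curvature vanishes and it is orthogonal to $\partial B$ along $\partial M$. All hypersurfaces below are two-sided, with unit normal $N$ and second fundamental form $A$. The \emph{index} $\Ind(M)$ is the index of the quadratic form
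\[
Q(\psi)=\int_M\left(|\nabla\psi|^2-|A|^2\psi^2\right)-\int_{\partial M}\mathrm{II}(N,N)\,\psi^2 .
\]

\subsection{Earlier Estimates and Main Results}
The estimates of \cite{Sar,ACS} give
\begin{equation}\label{known}
b_1(M)\leq\binom{n+1}{2}\Ind(M),\qquad b_{n-1}(M)\leq\binom{n+1}{2}\Ind(M).
\end{equation}
The first appears in both papers and the second in \cite{ACS}. For recent progress on surfaces see Caniato \cite{Can} and Carlotto \cite{Car}.

The other Betti numbers have been reached through curvature estimates. In a closed manifold of dimension at most seven, Chodosh, Ketover and Maximo \cite{CKM} proved that embedded minimal hypersurfaces of bounded index and volume have finitely many diffeomorphism types. Edelen \cite{Ed} extended this to dimension eight. In ambient dimension at most seven and under a volume bound, Song \cite{Song} bounded the total Betti number linearly by the index, and Cordero-Misteli and Franz \cite{CF} proved the free boundary version. In higher dimensions a limit of minimal hypersurfaces can be singular along a curve, and these arguments no longer apply. Simon \cite{Si23} showed that such singular sets can be very wild if the ambient metric may be perturbed. In a convex body the metric is flat, so that freedom is not available.

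Call a pair $(n,k)$ \emph{admissible} if $n\geq9$ and $2\leq k\leq n-2$, or if $n=8$ and $3\leq k\leq5$. Our first result is local.

\begin{thm}\label{thmA}
Let $(n,k)$ be admissible. There are smooth, properly embedded, area-minimizing hypersurfaces $S_j$ of the open unit ball of $\R^{n+1}$ with uniformly bounded volume and $b_k(S_j)\geq j$.
\end{thm}

The main result is the following.

\begin{thm}\label{thmB}
Let $(n,k)$ be admissible. There are a constant $I(n)$, convex bodies $B_j\subset\R^{n+1}$ converging smoothly to $\B$, and smooth, connected, properly embedded free boundary minimal hypersurfaces $M_j\subset B_j$ such that
\[
\Ind(M_j)+\operatorname{Vol}(M_j)\leq I(n)\qquad\text{and}\qquad b_k(M_j)\geq j .
\]
\end{thm}

Both theorems hold with coefficients in any field.

\begin{cor}\label{corC}
Let $n\geq9$ and $1\leq k\leq n-1$. There is a function $F$ such that $b_k(M;\R)\leq F(\Ind(M))$ for all free boundary minimal hypersurfaces $M$ of convex bodies in $\R^{n+1}$ if and only if $k=1$ or $k=n-1$.
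\end{cor}

The bodies in Theorem \ref{thmB} vary with $j$. The theorem excludes every estimate whose constants depend on volume and on curvature bounds for $\partial B$, but it does not decide what happens in $\B$ itself. It says nothing about $n\leq 7$.

Our hypersurfaces converge to the product of a Lawson cone with a line. A Lawson cone can be smoothed on either of its sides, and the two smoothings collapse different factors of its link. We force the side to alternate many times along the line. Each alternation creates homology, and none of them creates instability.

Several of the tools have precedents. Minimal hypersurfaces modelled on Jacobi fields of cylindrical cones were constructed by Sz\'ekelyhidi \cite{Sz}, who also used barriers involving a high power of a function of the axial variable. Our comparison argument is the method of sub-calibrations of De Philippis and Paolini \cite{DP}; see also \cite{DM}. The way we remove singularities is a simple case of the generic regularity method of Hardt and Simon \cite{HS} and of Chodosh, Mantoulidis and Schulze \cite{CMS}.

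Section 2 fixes notation and lists the results that we quote. Section 3 contains the mean curvature calculations and three general lemmas. The theorems are proved in Section 4, and the oscillating Jacobi field used there is constructed in the appendix.

\section{Notation and Conventions}
Fix an admissible pair and put $p=k-1$, $q=n-k-1$, $m=p+q=n-2$. Thus $m\geq7$ and $p,q\geq1$, or $m=6$ and $p,q\geq2$. Write $X=(u,v,y)\in\R^{p+1}\times\R^{q+1}\times\R$ and
\[
s=|u|^2+|v|^2,\qquad Z=q|u|^2-p|v|^2,\qquad \C=\{Z=0\}.
\]
The cone $\C$ is area-minimizing (see \cite{DM} and the references there). It is singular along the \emph{axis} $\{s=0\}$ and invariant under $G=O(p+1)\times O(q+1)$. Let $\alpha$ be the smaller root of $2\alpha^2-(m-3)\alpha+1=0$, and let $\beta=(m-3)/4$. Then $0<\alpha<\beta$.

For a smooth function $H$ on $\B$, a \emph{minimizer} is a set $E\subset\B$ that minimizes
\[
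\mathcal F(E)=\Per(E;\operatorname{int}\B)+\int_EH
\]
among all measurable subsets of $\B$. Minimizers exist. We identify $E$ with the set of points of $\B$ near which it has full measure, and write $\Sigma$ for its boundary relative to $\B$. On the regular part of $\Sigma$, the normal $N$ pointing into $E$ satisfies $\dv N=H$, and $\Sigma$ is orthogonal to $\partial\B$. We use the following results.

\begin{enumerate}[(R1)]
\item \emph{Compactness and regularity} \cite{Mag,GJ,Gr}. Minimizers for smoothly converging functions $H$ subconverge to a minimizer, with convergence of the boundaries and of their area measures. Blow-up sequences subconverge to sets of least perimeter in $\R^{n+1}$ or relative to a half-space. In the second case we always double the limit by reflection, which gives a set of least perimeter in $\R^{n+1}$. Convergence is smooth, up to $\partial\B$, near regular points of the limit. Area ratios, with the reflected part included near $\partial\B$, are almost monotone. A point with a flat tangent cone is regular.
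\item \emph{Strict maximum principle} \cite{Si87}. If two area-minimizing boundaries in an open set have disjoint regular parts, then they are disjoint.
\item \emph{Harnack inequality} \cite{BG}, in the form used in \cite{Si87}. There are $\theta,C>0$ depending only on $n$ with the following property. Let $\Sigma\ni X_0$ be an area-minimizing boundary in $B_r(X_0)$, and let $\psi\geq0$ be superharmonic on its regular part. Then the mean of $\psi$ over $\Sigma\cap B_{\theta r}(X_0)$ is at most $C$ times its infimum there.
\item \emph{Rotational hypersurfaces} \cite{Ot,BL}. A closed embedded minimal hypersurface of $\mathbb S^{p+2}\subset\R^{p+1}\times\R^2$ that is invariant under $O(p+1)$ is an equator or the Clifford hypersurface $S^p\times S^1$.
\end{enumerate}

\section{Preliminary Calculations}
Our barriers have the form $\{Z=f(s,y)\}$. At a point of such a set with $s>0$, put
\[
\sigma=f/s\in[-p,q],\qquad \tau=f_s,\qquad \upsilon=sf_{ss},\qquad W=(q-\sigma)(p+\sigma)+(\sigma-\tau)^2 .
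\]

\begin{lem}\label{MC}
Let $F=Z-f$. On $\{F=0,\ s>0\}$ we have $|\nabla F|^2=4sW+f_y^2$. Where this is positive, $\mathcal M[f]=\dv(\nabla F/|\nabla F|)$ satisfies
\[
\frac{|\nabla F|^3}{8s}\,\mathcal M[f]=P(\sigma,\tau,\upsilon)+\mathcal R,
\]
where
\begin{align*}
P&=-m\tau W-(p+\tau)(q-\tau)(\sigma-\tau)-2\upsilon(q-\sigma)(p+\sigma),\\
\mathcal R&=-\tfrac12Wf_{yy}+\frac{f_y^2}{4s}\big(q-p-(m+2)\tau-2\upsilon\big)-(\sigma-\tau)f_yf_{sy}.
\end{align*}
In particular, the linearization of $\mathcal M$ at $f=0$ is $-\mathcal Lf/(2\sqrt{pqs})$, with
\[
\mathcal Lf=4sf_{ss}+2(m-1)f_s+2f/s+f_{yy}.
\]
\end{lem}

\begin{proof}
Let $x=(u,v)$, $p'=p+\tau$, $q'=q-\tau$ and $T(u,v)=(q'u,-p'v)$. Then $\nabla_xF=2Tx$ and $D^2_xF=2T-4f_{ss}\,x\otimes x$. We have $\operatorname{tr}T=q'-p'-m\tau$ and $T^2=(q'-p')T+p'q'$. Hence
\[
\la Tx,x\ra=s(\sigma-\tau),\qquad |Tx|^2=sW,\qquad \la T^3x,x\ra=s\big((q'-p')W+p'q'(\sigma-\tau)\big).
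\]
It follows that $|\nabla_xF|^2\Delta_xF-D_x^2F(\nabla_xF,\nabla_xF)=8sP$. The remaining terms of $|\nabla F|^2\Delta F-D^2F(\nabla F,\nabla F)$ are
\[
-4sWf_{yy}+f_y^2\Delta_xF-8s(\sigma-\tau)f_yf_{sy}=8s\mathcal R.\qedhere
\]
\end{proof}

For $f=c(y)s^{-\beta}$ we have $\tau=-\beta\sigma$ and $\upsilon=\beta(\beta+1)\sigma$. In this case $W$ lies between positive constants depending only on $n$.

\begin{lem}\label{POS}
We have $P(\sigma,-\beta\sigma,\beta(\beta+1)\sigma)=\sigma\,\Pi(\sigma)$, where $\Pi\geq c(n)>0$ on $\R$.
\end{lem}

\begin{proof}
Expanding, with $m=4\beta+3$, gives
\[
\Pi(\sigma)=pq(2\beta^2-1)+(q-p)\beta(3\beta+2)\,\sigma+\beta(\beta+2)(2\beta+1)^2\sigma^2 .
\]
The discriminant is negative exactly when
\[
(q-p)^2\beta(3\beta+2)^2<4pq(2\beta^2-1)(\beta+2)(2\beta+1)^2 .
\]
If $m=6$, then $\beta=3/4$, $|q-p|\leq2$ and $pq\geq8$. The left side is then less than $55$ and the right side is greater than $68$. If $m\geq7$, then $\beta\geq1$, $|q-p|\leq4\beta+1$ and $pq\geq4\beta+2$. The right side minus the left side is then at least
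\[
128\beta^6+304\beta^5+152\beta^4-185\beta^3-252\beta^2-108\beta-16\geq23\beta^4.\qedhere
\]
\end{proof}

\begin{lem}\label{COMP}
Let $E$ be a minimizer. Let $U\subset O$ be relatively open subsets of $\B$ such that the boundary $S$ of $U$ in $O$ is a regular level set of a $C^2$ function, and such that $U\setminus E$ has compact closure in $O$. Suppose that $\xi$ is a $C^1$ vector field on $U\cup S$ with
\[
|\xi|\leq1,\qquad \dv\xi>H\ \text{ in }U,\qquad \la\xi,X\ra\leq0\ \text{ on }U\cap\partial\B,
\]
and that $\xi$ is the inner unit normal of $U$ along $S$. Then $U\subset E$.
\end{lem}

\begin{proof}
The divergence theorem on $U\setminus E$ gives
\[
\int_{U\setminus E}\dv\xi\leq\Per(E;\operatorname{int}\B)-\Per(E\cup U;\operatorname{int}\B).
\]
Since $\mathcal F(E)\leq\mathcal F(E\cup U)$, the right side is at most $\int_{U\setminus E}H$. So $U\setminus E$ has measure zero.
\end{proof}

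The lemma also applies to the complement of $E$, with $-H$ in place of $H$. The next fact is well known, and we include the short proof.

\begin{lem}\label{BLOW}
Let $X_0$ be a singular point of an area-minimizing boundary $\Sigma$. If $\psi>0$ solves $\Delta\psi+|A|^2\psi=0$ on the regular part of $\Sigma$ near $X_0$, then $\psi(X)\to\infty$ as $X\to X_0$.
\end{lem}

\begin{proof}
Let $i(r)$ be the infimum of $\psi$ in $B_r(X_0)$. By (R3) it is positive for small $r$. Suppose that it increases to a finite limit $i_0$ as $r\to0$. Applying (R3) to $\psi-i(r)$ shows that the mean of $|\psi-i_0|$ over $\Sigma\cap B_{\theta r}(X_0)$ tends to zero. So the constant $i_0>0$ solves the Jacobi equation on the regular part of a tangent cone at $X_0$. That cone has $A=0$ on its regular part and is therefore a hyperplane, a contradiction.
\end{proof}

\begin{lem}\label{DENS}
The density $\Theta_{p,q}$ of the cone over the Clifford hypersurface $S^p\times S^q$ satisfies $\Theta_{p,q}\leq\Theta_{p,1}$.
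\end{lem}

\begin{proof}
We have $\Theta_{p,q}=d_pd_q/d_{p+q}$, where $d_j=j^{j/2}\cdot2\pi^{(j+1)/2}/\Gamma(\frac{j+1}2)$. As a function of a real variable $j>0$,
\[
(\log d_j)''=\frac1{2j}-\sum_{i\geq0}\frac1{(j+2i+1)^2}>\frac1{2j}-\sum_{i\geq0}\frac1{(j+2i)(j+2i+2)}=0 .
\]
Hence $d_{p+q}/d_q\geq d_{p+1}/d_1$.
\end{proof}

\section{Proofs of Main Theorems}
The cone $\C\cap\B$ is unstable as a free boundary hypersurface. We stabilize and perturb it by a function $H$ supported in a thin shell near part of $\partial\B$. At the end the shell is cut away.

\subsection{A Minimization Problem}\label{setup}
Let $\vartheta:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $L$ large, let $\omega_0$ be a smooth even function on $[-1,1]$ with
\[
\omega_0'(y)=(3+2\beta)\,\vartheta\big(-L^{-1}\log(1-y)\big),\qquad 0\leq y<1 .
\]
On $\B$ we have $s\leq2(1-|y|)$, and so $s(|\omega_0''|+\omega_0'^2)\leq C(n)/L$. For $f=ce^{\omega_0}s^{-\beta}$ with $c\in\R$, it follows that $|\mathcal R|\leq C(n)|\sigma|/L$. By Lemma \ref{POS} we can fix $L=L(n)$ so that
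\begin{equation}\label{sub}
\mathcal M[ce^{\omega_0}s^{-\beta}]/Z\geq c(n)>0\quad\text{in $\B$, for all }c\neq0 .
\end{equation}
Fix $s_0=s_0(n)\in(0,1/4)$ such that $y\omega_0'>2+2\beta$ on $\partial\B\cap\{s\leq3s_0\}$.

Let $J$ be a positive integer. Let $\kappa$ be a smooth convex function on $\R$ that vanishes for $s\leq s_0$, is positive for $s>s_0$, and is as small as we please in $C^\infty([0,2])$. Put
\[
B_*=\{|X|^2+\kappa(s)\leq1\}.
\]
The compact sets $K=B_*\cup(\B\cap\{s\leq2s_0\})$ and $\Gamma=\partial\B\cap\{s\geq3s_0\}$ are disjoint. Choose cutoff functions $\chi_1,\chi$ of $(s,y)$ that vanish near $K$, with $\chi_1=1$ near $\Gamma$ and $\chi=1$ near $\spt\chi_1$. With $a$, $g$ and $y_0<\dots<y_{2J+1}$ as in Lemma \ref{JF}, define
\begin{gather*}
\omega=\omega_0+(2+\beta)\chi_1(|X|^2-1),\qquad
\varphi=s^{-\alpha}\big(a-\tfrac12\chi_1(|X|^2-1)g\big),\\
\Phi_\e=e^{-\omega}s^\beta(Z-\e\varphi),\qquad h=-\mathcal L\varphi/(2\sqrt{pqs}).
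\end{gather*}
The function $\Phi_\e$ extends continuously by zero to the axis, and $h$ is supported in $\spt\chi_1$. On $\partial\B$ we have $\la X,\nabla\omega\ra>2+2\beta$ and $\la X,\nabla\varphi\ra=2\varphi$. Therefore
\begin{equation}\label{bdry}
\la X,\nabla\Phi_\e\ra=-\big(\la X,\nabla\omega\ra-2-2\beta\big)\Phi_\e\quad\text{on }\partial\B .
\end{equation}

The critical points of $\Phi_0$ off the axis form a compact subset of $\spt\chi_1\setminus\C$. Let $\chi_2$ be a cutoff function equal to $1$ near them and supported in $\{\chi=1\}\setminus\C$. Set
\[
\xi_\e=(1-\chi_2)\nabla\Phi_\e/|\nabla\Phi_\e| .
\]
Since $\C$ is minimal, $\dv\xi_0=\gamma_0Z$ for a function $\gamma_0$ that is smooth off the axis. By \eqref{sub}, $\gamma_0\geq c(n)$ outside $\{\chi=1\}$. Fix $\Lambda>0$ with $\gamma_0+\Lambda\chi\geq c(n)$ everywhere. From now on we take
\[
H=-\Lambda\chi\,(Z-\e\varphi)+\e h+t\chi,\qquad 0\leq t\leq\e^2 .
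\]
This function is smooth and $G$-invariant, and it vanishes near $K$. All statements about small $\e>0$ are uniform in $t$ and in the choice of minimizer.

\begin{lem}\label{TRAP}
Let $\delta>0$. For small $\e$, every minimizer satisfies
\[
\{\Phi_\e>\e\delta\}\subset E\subset\{\Phi_\e\geq-\e\delta\}.
\]
\end{lem}

\begin{proof}
For small $\e$ the sets $\{\Phi_\e=\pm\e\delta\}$ miss $\spt\chi_2$. By \eqref{bdry} and Lemma \ref{COMP} with $O=\B$, it suffices to show that, on $\{|\Phi_\e|\geq\e\delta\}$, the field $\xi_\e$ is defined and $\dv\xi_\e-H$ has the sign of $\Phi_\e$.

Near the axis $H=0$, and the level set $\{\Phi_\e=c\}$ is $\{Z=f\}$ with
\[
f=ce^{\omega_0}s^{-\beta}\big(1+(\e/c)\,e^{-\omega_0}a\,s^{\beta-\alpha}\big).
\]
If $|c|\geq\e\delta$, then as $s\to0$ we have, uniformly in $c$ and $\e$,
\[
\tau=\sigma(-\beta+o(1)),\qquad \upsilon=\sigma(\beta(\beta+1)+o(1)),\qquad \mathcal R=O(s|\sigma|).
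\]
So $W>0$ and $P+\mathcal R=\sigma(\Pi(\sigma)+o(1))$, which has the sign of $c$. This proves the claim for $s\leq s_1$, where $s_1$ depends on $\delta$ but not on $\e$.

On $\{s\geq s_1\}$ the field $\xi_\e$ is smooth in $(X,\e)$ for small $\e$. Along $\{Z=\e\varphi\}$ its divergence is $\mathcal M[\e\varphi]=\e h+O(\e^2)$. Hence
\[
\dv\xi_\e-H=(\gamma_0+\Lambda\chi+o(1))(Z-\e\varphi)+O(\e^2)\qquad\text{as }\e\to0 .
\]
The first term dominates where $|\Phi_\e|\geq\e\delta$.
\end{proof}

In particular $E\to\B\cap\{Z>0\}$ as $\e\to0$. Suppose that $E$ is $G$-invariant. By (R1), on any fixed region $\{s\geq s_1\}$ and for small $\e$, we have
\begin{equation}\label{graph}
E=\{Z>f(s,y)\},\qquad\text{with $f\to0$ smoothly up to $\partial\B$ as $\e\to0$.}
\end{equation}
The next lemma determines on which side of $\Sigma$ the axis lies.

\begin{lem}\label{SIGN}
Let $|y_*|\leq1$ and $a(0,y_*)\neq0$. There is a neighbourhood $V$ of $(0,0,y_*)$ in $\B$ such that, for small $\e$,
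\begin{enumerate}[(a)]
\item $V\cap\{Z\geq0\}\subset E$ if $a(0,y_*)<0$;
\item $V\cap\{Z\leq0\}\subset\B\setminus\overline E$ if $a(0,y_*)>0$.
\end{enumerate}
\end{lem}

\begin{proof}
We prove (a). Part (b) follows by exchanging $u$ and $v$ and passing to the complement. Let $O=\B\cap\{s<s_2,\ |y-y_*|<2\eta\}$. Choose $\eta$, and then $s_2<s_0$, so small that $\varphi\leq-2$ on $O$ and $|y-y_*|<\eta$ on $O\cap\partial\B$. Put
\[
\ell(y)=\max\{0,\ \eta^{-2}(y-y_*)^2-1\},\qquad
\Psi=e^{-\omega_0}s^\beta(Z+\e s)-\e\delta\,\ell^m .
\]
For $c>0$ the level set $\{\Psi=c\}$ avoids the axis. It is $\{Z=f\}$ with
\[
f=b(y)s^{-\beta}-\e s,\qquad b=e^{\omega_0}(c+\e\delta\ell^m).
\]
Let $\sigma_1=bs^{-\beta-1}\in(0,q+\e]$. Then $\sigma=\sigma_1-\e$, $\tau=-\beta\sigma_1-\e$ and $\upsilon=\beta(\beta+1)\sigma_1$. So $W>0$ and, for small $\e$,
\[
P=\sigma_1\Pi(\sigma_1)+\e\big(mpq+O(\sigma_1+\e)\big)\geq c(n)(\sigma_1+\e).
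\]
We have $|b''|+b'^2/b\leq C(b+\e\delta\ell^{m-2})$, with $C$ independent of $s_2,c,\delta,\e$. Separating the cases $\ell^2\geq\sqrt s$ and $\ell^2<\sqrt s$ gives $\ell^{m-2}\leq s^{-1/2}\ell^m+s^{\beta}$. Therefore
\[
|\mathcal R|\leq C\big(|b''|+b'^2/b\big)s^{-\beta}\leq C\big(\sqrt s\,\sigma_1+\delta\e\big).
\]
After decreasing $s_2$, and for small $\delta$, we obtain $\dv(\nabla\Psi/|\nabla\Psi|)>0=H$ on $O\cap\{\Psi>0\}$. On the part of this set lying in $\partial\B$, the function $\ell$ vanishes and $\la X,\nabla\Psi\ra=(2+2\beta-y\omega_0')\Psi<0$.

On $O\setminus E$, Lemma \ref{TRAP} and $\varphi+s\leq-1$ give
\[
\Psi\leq\e\big(\delta-\delta\ell^m-e^{-\omega_0}s^\beta\big).
\]
Fix $\delta$ so small that the right side is negative for $s\geq s_2/2$. It is also nonpositive for $|y-y_*|\geq\sqrt2\,\eta$. Thus Lemma \ref{COMP} applies to $U=O\cap\{\Psi>c\}$ for every $c>0$. It follows that $E$ contains $V\cap\{Z+\e s>0\}$, where $V=O\cap\{|y-y_*|<\eta\}$.

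It remains to show that no point of the axis in $V$ belongs to $\Sigma$. A blow-up of $E$ at such a point would be a set of least perimeter containing $\{Z+\e s>0\}$, with the origin on its boundary. This boundary would meet $\C$ but not the regular part of $\C$, contrary to (R2).
\end{proof}

\subsection{Regularity}

\begin{lem}\label{OFF}
For small $\e$ and every $G$-invariant minimizer, $\Sigma$ is smooth up to $\partial\B$ away from the axis, and $\Sigma\cap\{0<s<s_0\}$ is connected.
\end{lem}

\begin{proof}
An $O(p+1)$-invariant minimizing hypercone in $\R^{p+1}\times\R$ is flat, because its link is a union of parallel spheres.

Let $X=(u,v,y)$ be a singular point off the axis. A tangent cone at $X$ is invariant under translations tangent to the orbit of $X$. If $u,v\neq0$, it is the product of $\R^{n-2}$ with a minimizing cone in $\R^3$, and so it is flat. Hence $u=0$ or $v=0$, and by symmetry we may assume $u=0$. The tangent cone is then $C'\times\R^q$, where $C'\subset\R^{p+1}\times\R^2$ is $O(p+1)$-invariant. The same two observations show that $C'$ has flat tangent cones away from its vertex. Its link is therefore smooth. By (R4) and Lemma \ref{DENS}, the density at $X$ is $\Theta_{p,1}\geq\Theta_{p,q}$.

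Suppose that such points $(0,v_i,y_i)$ exist for a sequence $\e_i\to0$. By \eqref{graph}, $v_i\to0$. Rescale by $|v_i|^{-1}$ about $(0,0,y_i)$ and pass to a $G$-invariant limit. The unscaled hypersurfaces converge to $\C$, so by almost monotonicity the limit has density at most $\Theta_{p,q}$ at infinity. It has density at least $\Theta_{p,q}$ at each point $(0,v,0)$ with $|v|=1$. It is thus a cone about each of these points, and hence invariant under all translations in $v$. By our first observation it is flat. This contradicts $\Theta_{p,q}>1$.

By \eqref{graph}, all components of $\Sigma\cap\{0<s<s_0\}$ but one lie in $\{s<s_1\}$, where $s_1$ is as small as we please. The area of $\Sigma$ in this region is $O(s_1^{(n-1)/2})$. The closure of such a component is stationary with free boundary, since the axis is removable by a cutoff argument. By monotonicity its area is at least $c(n)$. So there is no such component.
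\end{proof}

The union and the intersection of two minimizers are minimizers. For each $t$ there is therefore a largest minimizer $E_t$, and it is $G$-invariant. Since $\chi\geq0$, the same comparison gives $E_{t'}\subset E_t$ for $t<t'$. Write $\Sigma_t$ for the relative boundary of $E_t$.

\begin{lem}\label{GEN}
For each small $\e$, the hypersurface $\Sigma_t$ is smooth for almost every $t\in[0,\e^2]$.
\end{lem}

\begin{proof}
Since $a(0,\pm1)\neq0$, Lemma \ref{SIGN} shows that $\Sigma_t$ misses the poles $(0,0,\pm1)$. So all singular points lie in the set $Y_t=\Sigma_t\cap\{s=0\}\subset\operatorname{int}\B$. Let $O=\operatorname{int}\B\cap\{s<s_0\}$. In $O$ each $\Sigma_t$ is area-minimizing and has connected regular part.

\emph{Step 1: separation.} For $t<t'$, the difference $w=f_{t'}-f_t\geq0$ of the functions in \eqref{graph} satisfies a linear equation $-\mathcal Aw=(t'-t)\chi$. Here $\mathcal A$ is uniformly elliptic with bounded coefficients. A barrier in a small disk where $\chi=1$, followed by the weak Harnack inequality, gives
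\begin{equation}\label{sep}
(f_{t'}-f_t)(s_0/2,0)\geq c\,(t'-t),
\end{equation}
with $c>0$ independent of $t,t'$. By Hopf's maximum principle and connectedness, the regular parts of $\Sigma_t$ and $\Sigma_{t'}$ in $O$ are disjoint. By (R2), $\Sigma_t\cap\Sigma_{t'}\cap O=\emptyset$.

We may thus define a function $T$ on $\bigcup_tY_t$ by $T=t$ on $Y_t$. It is continuous, because the sets $E_t$ are nested and the sets $Y_t$ are disjoint. For all but countably many $t$, the set $Y_t$ has length zero.

\emph{Step 2: $T$ is flat at singular points.} Let $Y_t$ have length zero, and let $X_0\in Y_t$ be singular. We claim that $|T(X)-t|=o(|X-X_0|)$ as $X\to X_0$. If not, there are a constant $D$ and a monotone sequence $t_i\to t$, with $t_i\neq t$, such that
\[
\dist(X_0,\Sigma_{t_i})\leq D|t_i-t| .
\]
The limit of $E_{t_i}$ is a $G$-invariant minimizer for the parameter $t$. It is nested with $E_t$ and has $X_0$ on its boundary. By (R2), Hopf's maximum principle and Lemma \ref{OFF}, it equals $E_t$ in $O$.

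Over compact subsets of the regular part of $\Sigma_t\cap O$, the hypersurface $\Sigma_{t_i}$ is therefore the normal graph of a function $w_i\to0$ of one sign. At a fixed point $X_1\in\Sigma_t$ with $(s,y)=(s_0/2,0)$, \eqref{sep} gives $|w_i(X_1)|\geq c|t_i-t|$. By the Harnack inequality, $w_i/w_i(X_1)$ subconverges to a positive Jacobi field. By Lemma \ref{BLOW}, this field tends to infinity at $X_0$. We can thus choose a small $r$ such that $\partial B_r(X_0)$ misses $Y_t$ and, for large $i$,
\begin{equation}\label{far}
\dist(\,\cdot\,,\Sigma_{t_i})>D|t_i-t|\quad\text{on }\Sigma_t\cap\partial B_r(X_0).
\end{equation}

Let $z$ be a shortest vector from $\Sigma_t\cap\overline{B_r(X_0)}$ to $\Sigma_{t_i}$. Then $|z|\leq D|t_i-t|$, and $(\Sigma_t\cap B_r(X_0))+z$ touches $\Sigma_{t_i}$ from one side. By (R2) their regular parts meet. By Hopf's maximum principle, some component $S$ of the regular part of $\Sigma_t\cap B_r(X_0)$ satisfies $S+z\subset\Sigma_{t_i}$; here we use that the singular set of $\Sigma_{t_i}$ lies on a line and cannot disconnect $S+z$. There is no nonzero compactly supported stationary varifold, so $\overline S$ meets $\partial B_r(X_0)$. This contradicts \eqref{far} and proves the claim.

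\emph{Step 3.} A real function on a subset of a line maps the set of points where its relative derivative is zero to a null set. By Step 2, the set of $t$ for which $\Sigma_t$ is singular is null.
\end{proof}

From now on $E=E_t$ and $\Sigma=\Sigma_t$, where $\e$ is small and $t$ is chosen so that $\Sigma$ is smooth.

\subsection{Unbounded Topology}

\begin{lem}\label{TOP}
Let $\Omega$ be a convex open set with $B_{1/2}(0)\subset\Omega\subset\B$. For small $\e$ we have $b_k(\Sigma\cap\Omega)\geq J$ over any field.
\end{lem}

\begin{proof}
For a small $r>0$ and $1\leq i,j\leq J$, consider the solid cylinders
\[
D_i=\{v=0,\ |u|\leq r,\ y_{2i-1}\leq y\leq y_{2i+1}\},\qquad
D_j'=\{u=0,\ |v|\leq r,\ y_0\leq y\leq y_{2j}\}
\]
in $B_{1/2}(0)$. Recall that $(-1)^ia(0,y_i)>0$. Apply Lemma \ref{SIGN} to the ends of the cylinders and Lemma \ref{TRAP} to their sides. This gives $\partial D_i\subset E$ and $\partial D_j'\subset\B\setminus\overline E$.

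These boundaries are spheres of dimensions $k$ and $n-k$. The cylinder $D_i$ misses $\partial D_j'$ when $i\neq j$, and it meets $\partial D_i'$ transversally at the single point $(0,0,y_{2i})$. So the linking number of $\partial D_i$ and $\partial D_j'$ is $\pm\delta_{ij}$. The classes $[\partial D_i]$ are therefore independent in $H_k(\overline E\cap\Omega)$. Since $\Omega$ is contractible, the Mayer--Vietoris sequence shows that $H_k(\Sigma\cap\Omega)\to H_k(\overline E\cap\Omega)$ is onto.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
We may assume that $H=0$ on $B_{1/2}(0)$, so $\Sigma$ is area-minimizing there. Its area tends to that of $\C$ as $\e\to0$. Apply Lemma \ref{TOP} with $J=j$ and $\Omega=B_{1/2}(0)$, and dilate by $2$.
\end{proof}

\subsection{The Convex Body and the Index Bound}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $M=\Sigma\cap B_*$. It is smooth, embedded and minimal. By Lemma \ref{OFF} and \eqref{graph} it is connected. By Lemma \ref{TOP} with $\Omega=\operatorname{int}B_*$, we have $b_k(M)\geq J$. For small $\e$ its volume is at most twice that of $\C\cap\B$.

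\emph{The body.} We perturb $B_*$ so that its boundary becomes orthogonal to $M$. On $\{s\geq s_0/8\}$ write $\Sigma=\{F=0\}$ with $F=Z-f(s,y)$. Regard $G$-invariant functions on this part of $\Sigma$ as functions of $(s,y)$, and extend them to $\B\cap\{s\geq s_0/8\}$ in that way. As $\Sigma$ is orthogonal to $\partial\B$, we can write
\[
\la X,N\ra=(1-|X|^2)h_1\quad\text{on }\Sigma .
\]
Put $h_2=\la\nabla s,N\ra$ and $h_3=\la\nabla F,N\ra$ on $\Sigma$. As $\e\to0$, the functions $h_1$ and $h_2$ tend to zero smoothly, while $h_3$ stays bounded away from zero. With $\chi_3=\vartheta(4s/s_0)$, define
\[
\Upsilon=e^{2\chi_3h_1F/h_3}\,(|X|^2-1)+\kappa\big(s-\chi_3h_2F/h_3\big),\qquad B=\{X\in\B:\Upsilon\leq0\}.
\]
We have $\Upsilon\geq0$ on $\partial\B$, and $\Upsilon\to|X|^2-1+\kappa(s)$ smoothly on $\B$. The limit is uniformly convex. So for small $\e$ the set $B$ is a convex body, as close to $B_*$ in $C^\infty$ as we please.

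On $\Sigma$ we have $\Upsilon=|X|^2-1+\kappa(s)$, and hence $\Sigma\cap B=M$. Near $\{s\leq s_0/2\}$ the boundary $\partial B$ coincides with $\partial\B$, so it is orthogonal to $\Sigma$ there. On $\Sigma\cap\{s\geq s_0/2\}$,
\[
\la\nabla\Upsilon,N\ra=2h_1(|X|^2-1)+2\la X,N\ra+\kappa'(s)(h_2-h_2)=0 .
\]
Thus $M$ is a free boundary minimal hypersurface of $B$.

\emph{The index.} Below, $C$ depends only on $n$, provided that $\kappa$ and then $\e$ are small enough. The set $E$ minimizes $\mathcal F$ among all competitors, symmetric or not, and $H=0$ on $\{s\leq2s_0\}$. So $\Sigma\cap\{s<2s_0\}$ is stable under compactly supported free boundary variations in $\B$. Consequently there is a function $\rho>0$ on $\Sigma\cap\{s<3s_0/2\}$ with
\[
\Delta\rho+|A|^2\rho=0,\qquad \partial_\nu\rho=\rho\ \text{ on }\partial\B,
\]
where $\nu$ is the outer conormal. By \eqref{graph} and the Harnack and Schauder estimates, $|\nabla\log\rho|\leq C$ on $\{s=s_0/2\}$.

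Split $M$ into $M'=M\cap\{s\leq s_0/2\}$ and $M''=M\cap\{s\geq s_0/2\}$. The contribution of $M'$ to $Q(\psi)$ equals
\[
\int_{M'}\rho^2|\nabla(\psi/\rho)|^2+\int_{M'\cap M''}\psi^2\,\partial_\nu\log\rho .
\]
On $M''$ we have $|A|\leq C$, and on $\partial B$ we have $\mathrm{II}\leq2$. Therefore
\[
Q(\psi)\geq\int_{M''}|\nabla\psi|^2-C\int_{M''}\psi^2-C\int_{\partial M''}\psi^2 .
\]
The domain $M''$ is $C$-bi-Lipschitz to the fixed compact Lipschitz manifold $\C\cap\B\cap\{s\geq s_0/2\}$. By the trace inequality and Rellich's theorem, the right side is nonnegative on a subspace whose codimension is bounded in terms of $n$. This bounds $\Ind(M)$ independently of $J$, $\kappa$ and $\e$.

Finally, for each $j$ take $J=j$, choose $\kappa=\kappa_j$ with $\kappa_j\to0$ smoothly, and then choose $\e$ small enough.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
For $k=1$ and $k=n-1$ use \eqref{known}. For the other degrees use Theorem \ref{thmB}, in which the index takes only finitely many values.
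\end{proof}

\appendix
\section{A Jacobi Field with Many Changes of Sign}
Put $\mu=2+2\alpha$.

\begin{lem}\label{JF}
For each $J$ there are a smooth function $a(s,y)$ on $\{0\leq s\leq1-y^2\}$, a function $g\in C_c^\infty(-\frac12,\frac12)$, and points $0<y_0<\dots<y_{2J+1}<\frac14$ such that
\begin{enumerate}[(a)]
\item $\mathcal L(s^{-\alpha}a)=0$, and $\la X,\nabla a\ra-\mu a=g(y)$ on $\partial\B$;
\item $(-1)^ia(0,y_i)>0$ for all $i$;
\item $a(0,1)\neq0$ and $a(0,-1)\neq0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\lambda=(m-2-4\alpha)/2$, which is positive. The equation in (a) reads
\[
4sa_{ss}+2(2\lambda+1)a_s+a_{yy}=0 .
\]
It is solved by the homogeneous polynomials $P_j=|X|^jC_j(y/|X|)/C_j(1)$, where $C_j$ is the Gegenbauer polynomial of parameter $\lambda$. We have $P_j(0,y)=y^j$ and $|P_j|\leq1$ on $\B$. By Markov's inequality, each derivative of $P_j$ in $(s,y)$ grows at most polynomially in $j$.

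Any $g\in C_c^\infty(-\frac12,\frac12)$ has an expansion $g=\sum g_jC_j/C_j(1)$ with rapidly decreasing coefficients
\[
g_j=c_\lambda(j+\lambda)\int g(z)\,C_j(z)\,(1-z^2)^{\lambda-1/2}\,dz,\qquad c_\lambda>0 .
\]
If $(j-\mu)a_j=g_j$ for all $j$, then $a=\sum a_jP_j$ is smooth and satisfies (a).

Fix an integer $d>\max\{\mu,2J+1\}$. The polynomials $C_0,\dots,C_d$ are independent on $(-\frac12,\frac12)$. So we may prescribe $a_0,\dots,a_d$ arbitrarily and choose $g$ to depend linearly on them. Prescribe
\[
\sum_{j\leq d}a_jy^j=\prod_{i=1}^d(i\eta-y).
\]
As $\eta\to0$, the function $a$ stays bounded in a fixed finite-dimensional space. Hence $\eta^{-d}a(0,\eta y)\to\prod_i(i-y)$ locally uniformly. For small $\eta$ this gives (b), with $y_i=(i+\frac12)\eta$.

Condition (b) is open and (a) is linear. By the symmetry $y\mapsto-y$, to obtain (c) it is enough to find one solution of (a) with $a(0,1)\neq0$. Take $g$ with $g_j=0$ for $j\leq\mu$, and set $a_j=0$ for these $j$. Then
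\[
a(0,1)=\int_0^1y^{-\mu-1}\sum_{j>\mu}g_jy^j\,dy=c_\lambda\int g(z)\,\mathcal K(z)\,(1-z^2)^{\lambda-1/2}\,dz,
\]
where, by the generating function of the Gegenbauer polynomials,
\[
\mathcal K(z)=\int_0^1y^{-\mu-1}\Big(\frac{\lambda(1-y^2)}{(1-2yz+y^2)^{\lambda+1}}-\sum_{j\leq\mu}(j+\lambda)C_j(z)y^j\Big)dy .
\]
The function $\mathcal K$ is real-analytic on $(-1,1)$ and tends to $+\infty$ as $z\to1$. So it is not a polynomial on $(-\frac12,\frac12)$. We can therefore choose $g$ orthogonal to $C_j$ for all $j\leq\mu$, but not to $\mathcal K$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ACS} L. Ambrozio, A. Carlotto and B. Sharp. \textit{Index estimates for free boundary minimal hypersurfaces}, Math. Ann. \textbf{370} (2018), 1063--1078.
\bibitem{BG} E. Bombieri and E. Giusti. \textit{Harnack's inequality for elliptic differential equations on minimal surfaces}, Invent. Math. \textbf{15} (1972), 24--46.
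\bibitem{BL} F. Brito and M. L. Leite. \textit{A remark on rotational hypersurfaces of $S^n$}, Bull. Soc. Math. Belg. S\'er. B \textbf{42} (1990), 303--318.
\bibitem{Can} R. Caniato. \textit{Topology, Morse index, and area of minimal surfaces in three-manifolds}, arXiv:2609.32001.
\bibitem{Car} A. Carlotto. \textit{There exist no embedded index six minimal surfaces in the round three-sphere}, arXiv:2611.36543.
\bibitem{CKM} O. Chodosh, D. Ketover and D. Maximo. \textit{Minimal hypersurfaces with bounded index}, Invent. Math. \textbf{209} (2017), 617--664.
\bibitem{CMS} O. Chodosh, C. Mantoulidis and F. Schulze. \textit{Generic regularity for minimizing hypersurfaces in dimensions 9 and 10}, arXiv:2302.02253.
\bibitem{CF} S. Cordero-Misteli and G. Franz. \textit{Estimating the Morse index of free boundary minimal hypersurfaces through covering arguments}, arXiv:2206.02105.
\bibitem{DM} G. De Philippis and F. Maggi. \textit{Sharp stability inequalities for the Plateau problem}, J. Differential Geom. \textbf{96} (2014), 399--456.
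\bibitem{DP} G. De Philippis and E. Paolini. \textit{A short proof of the minimality of Simons cone}, Rend. Semin. Mat. Univ. Padova \textbf{121} (2009), 233--241.
\bibitem{Ed} N. Edelen. \textit{Degeneration of 7-dimensional minimal hypersurfaces which are stable or have a bounded index}, Arch. Ration. Mech. Anal. \textbf{248} (2024).
\bibitem{Gr} M. Gr\"uter. \textit{Optimal regularity for codimension one minimal surfaces with a free boundary}, Manuscripta Math. \textbf{58} (1987), 295--343.
\bibitem{GJ} M. Gr\"uter and J. Jost. \textit{Allard type regularity results for varifolds with free boundaries}, Ann. Scuola Norm. Sup. Pisa \textbf{13} (1986), 129--169.
\bibitem{HS} R. Hardt and L. Simon. \textit{Area minimizing hypersurfaces with isolated singularities}, J. Reine Angew. Math. \textbf{362} (1985), 102--129.
\bibitem{Mag} F. Maggi. \textit{Sets of Finite Perimeter and Geometric Variational Problems}, Cambridge University Press, 2012.
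\bibitem{Ot} T. Otsuki. \textit{Minimal hypersurfaces in a Riemannian manifold of constant curvature}, Amer. J. Math. \textbf{92} (1970), 145--173.
\bibitem{Ros} A. Ros. \textit{One-sided complete stable minimal surfaces}, J. Differential Geom. \textbf{74} (2006), 69--92.
\bibitem{Sar} P. Sargent. \textit{Index bounds for free boundary minimal surfaces of convex bodies}, arXiv:1605.09143.
\bibitem{Savo} A. Savo. \textit{Index bounds for minimal hypersurfaces of the sphere}, Indiana Univ. Math. J. \textbf{59} (2010), 823--837.
\bibitem{Si87} L. Simon. \textit{A strict maximum principle for area minimizing hypersurfaces}, J. Differential Geom. \textbf{26} (1987), 327--335.
\bibitem{Si23} L. Simon. \textit{Stable minimal hypersurfaces in $\R^{N+1+\ell}$ with singular set an arbitrary closed $K\subset\{0\}\times\R^\ell$}, Ann. of Math. \textbf{197} (2023), 1205--1234.
\bibitem{Song} A. Song. \textit{Morse index, Betti numbers, and singular set of bounded area minimal hypersurfaces}, Duke Math. J. \textbf{172} (2023).
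\bibitem{Sz} G. Sz\'ekelyhidi. \textit{Minimal hypersurfaces with cylindrical tangent cones}, arXiv:2107.14786.
\end{thebibliography}
\end{document}
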